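\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Pbb{\mathbb{P}}
\def\Bp{\mathbb{B}_+}
\def\Kbar{\overline{K}}
\def\hhat{\hat h}
\def\hv{\mathbf{h}}
\def\Lcal{\mathcal{L}}
\def\Xcal{\mathcal{X}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\title[Marked points and isotrivial factors]{Marked points and isotrivial factors of families of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

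\begin{abstract}
Let $f$ be a dominant rational self-map of a projective variety over a complex function field. We prove that if the orbits of bounded height and bounded degree are Zariski dense, then $f$ has a canonical constant factor over which all relative dynamical degrees equal one. No further hypothesis on $f$ is needed. For automorphisms, this removes the assumption on saddle points from Y.~Zhang's theorem on stable marked points, and weakens his assumption on eigendivisors to cohomological hyperbolicity.

We deduce the Kawaguchi--Silverman conjecture for non-isotrivial cohomologically hyperbolic endomorphisms with a single expansion rate, and for generic orbits of rational maps of this kind. Finally, we construct a dense orbit with quadratic height growth which shows that boundedness cannot be relaxed to polynomial growth, and that the natural relative form of the conjecture is false.
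\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $B$ be a smooth complex projective variety of positive dimension, and let $K=\C(B)$. A dynamical system over $K$ is a family parameterized by $B$, and its $K$-points are the \emph{marked points} of the family. Northcott's theorem fails over $K$: in a constant family, each constant point has an orbit of bounded height. For maps of $\Pbb^1$ of degree at least two, this is the only way in which an infinite orbit can have bounded height, by results of Benedetto, Baker and DeMarco \cite{Ben,Bak,DeM}. Gauthier and Vigny obtained geometric Northcott theorems for polarized endomorphisms and for H\'enon maps \cite{GV1,GV2}.

Zhang \cite{Zh} studied automorphisms $f$ of smooth projective varieties over $K$ under two hypotheses.
\begin{enumerate}
\item[(H1)] There are nef $\R$-divisors $D^\pm$ with $(f^{\pm1})^*D^\pm\sim_\R\lambda_\pm D^\pm$, where $\lambda_\pm>1$ is the first dynamical degree of $f^{\pm1}$, and $D^++D^-$ is big.
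\item[(H2)] The saddle periodic points of the fibers are Zariski dense in the total space.
\end{enumerate}
Under (H1) he constructed a canonical height and proved that it has a gap at zero. Under (H1) and (H2) he proved that the marked points of canonical height zero are not dense unless $f$ is birationally isotrivial, and he deduced the Kawaguchi--Silverman conjecture in the non-isotrivial case.

The most general earlier results come from model theory. Chatzidakis and Hrushovski \cite{CH1,CH2} proved that density of the bounded orbits of $K$-points forces isotriviality for primitive maps of topological degree at least two, and also for the maps that they call fixed-field-free. For arbitrary maps, Chatzidakis \cite{Cha} obtained a constant factor of the same topological degree. This equality of degrees gives no information for automorphisms.

Our aim is a Northcott theorem which holds for all rational maps and all points of bounded degree, and which accounts for all the dynamical degrees.

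\subsection{Some definitions and notations}
Throughout, $X\subset\Pbb^s_K$ is a geometrically integral projective variety of dimension $d\geq1$, and $f\colon X\dashrightarrow X$ is a dominant rational map over $K$. We fix an ample divisor on $B$ and let $h\colon X(\Kbar)\to\R_{\geq0}$ be the associated naive height. The \emph{degree} of $x\in X(\Kbar)$ is $[K(x):K]$.

\subsubsection*{Dynamical degrees}
For an ample divisor $H$, set $\lambda_i(f)=\lim_n((f^n)^*H^i\cdot H^{d-i})^{1/n}$. The \emph{multipliers} of $f$ are the numbers $\mu_i=\lambda_i(f)/\lambda_{i-1}(f)$, $1\leq i\leq d$. They satisfy $\mu_1\geq\dots\geq\mu_d$, and we put $\mu_{d+1}=0$. The map is \emph{cohomologically hyperbolic} if no multiplier equals $1$. In that case $p$ denotes the index with $\mu_p>1>\mu_{p+1}$. Relative dynamical degrees are recalled in Section~\ref{sec:neutral}.

\subsubsection*{Isotriviality}
A system over $K$, or over an extension of $K$, is \emph{constant} if it comes by base change from a system $(Y,g)$ over $\C$. We call $f$ \emph{birationally isotrivial} if it is birationally conjugate over $\Kbar$ to a constant system. The general members of the family are then birationally conjugate to each other, which is the condition used in \cite{Zh}.

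\subsubsection*{Bounded orbits}
Let $S_N(C,\delta)$ be the set of $x\in X(\Kbar)$ of degree at most $\delta$ such that $x,f(x),\dots,f^N(x)$ are defined and have height at most $C$.

\subsection{The Northcott property}
\begin{thm}[cf.\ Propositions~\ref{prop:factor} and~\ref{prop:hyp}]\label{thm:main}
Suppose that, for some $C$ and $\delta$, the set $S_N(C,\delta)$ is Zariski dense for every $N$. Then there are a complex projective variety $Y$, a dominant rational self-map $g$ of $Y$, and a dominant $K$-rational map $\pi\colon X\dashrightarrow Y_K$ with $\pi\circ f=g\circ\pi$, such that the following hold.
\begin{enumerate}
\item All dynamical degrees of $f$ relative to $\pi$ equal $1$. Hence $f$ and $g$ have the same multipliers different from $1$, counted with multiplicity. In particular $\lambda_1(f)=\lambda_1(g)$ and $\max_i\lambda_i(f)=\max_i\lambda_i(g)$.
\item For some $N$ and some dense open $U\subset X$, we have $\pi(S_N(C,\delta)\cap U)\subset Y(\C)$.
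\item If $f$ is cohomologically hyperbolic, then $f$ is birationally isotrivial. If moreover $\delta=1$, then $\pi$ is birational.
\end{enumerate}
\end{thm}

The factor $Y$ is canonical: it is the \emph{core} of the total space of the family, constructed in Theorem~\ref{thm:core}. It may be a point. Conversely, the constant points of a birationally isotrivial map satisfy the hypothesis of the theorem, so (3) characterizes birational isotriviality among cohomologically hyperbolic maps.

For $\delta=1$, assertion (3) can also be approached through \cite{CH1}, by checking that such maps are fixed-field-free. Assertion (1) is the counterpart, for all dynamical degrees, of the theorem of Chatzidakis, who controls the fibers of her factor in model-theoretic terms. Our proof does not use these results, but it owes ideas to the same area. Replacing an arithmetic condition by a differential equation goes back to Buium \cite{Bui}, and linearizing on jets to Pillay and Ziegler \cite{PZ}. The core is modeled on Campana's quotient \cite{Cam} and on canonical bases.

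For automorphisms, a bound along a subsequence is enough.

\begin{cor}\label{cor:aut}
Let $X$ be smooth, let $f$ be any automorphism, and let $x\in X(\Kbar)$. Then $h(f^n(x))$ either stays bounded or tends to infinity as $n\to+\infty$. If the forward orbit of $x$ is Zariski dense, then it tends to infinity unless $f$ has a constant factor as in Theorem~\ref{thm:main}(1).
\end{cor}

\subsection{Height functions}
Let $X$ be normal and let $f$ be a cohomologically hyperbolic automorphism. In Section~\ref{sec:heights} we define forward and backward canonical heights $\hhat^\pm\colon X(\Kbar)\to\R_{\geq0}$ and a proper $f$-invariant closed subset $\Bp\subset X_{\Kbar}$. We put $\hhat=\hhat^++\hhat^-$ and call $x$ \emph{stable} if $\hhat(x)=0$. Outside $\Bp$, the stable points are those whose two-sided orbit has bounded height.

\begin{thm}\label{thm:heights}
In this setting, fix $\delta\geq1$, and consider the points $x\notin\Bp$ of degree at most $\delta$.
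\begin{enumerate}
\item There is $\varepsilon>0$ such that $\hhat(x)<\varepsilon$ implies $\hhat(x)=0$. Moreover, $\hhat^+(x)=0$ if and only if $\hhat^-(x)=0$.
\item The Zariski closure of the stable ones is a finite union of periodic subvarieties, on each of which the return map is birationally isotrivial.
\end{enumerate}
In particular, the stable points of degree at most $\delta$ are not Zariski dense unless $f$ is birationally isotrivial.
\end{thm}

Hypothesis (H1) implies cohomological hyperbolicity, and under (H1) one can take for $\hhat^\pm$ the absolute values of Zhang's heights. So Theorem~\ref{thm:heights} contains \cite[Theorem 1.2]{Zh}, with (H2) removed, and it also describes the stable locus in every dimension.

\subsection{Kawaguchi--Silverman conjecture}
For a point $x$ whose forward orbit is defined, let $\underline\alpha_f(x)$ and $\overline\alpha_f(x)$ be the lower and upper limits of $(1+h(f^n(x)))^{1/n}$. We write $\alpha_f(x)$ when they agree. Over number fields, Kawaguchi and Silverman \cite{KS1} conjectured that $\alpha_f(x)=\lambda_1(f)$ for dense orbits. An orbit is \emph{generic} if it is infinite and meets every proper closed subset in a finite set.

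\begin{thm}\label{thm:KS}
Let $f$ be cohomologically hyperbolic and not birationally isotrivial, and let $x\in X(\Kbar)$. Assume that the forward orbit of $x$ is defined and generic, or that $X$ is normal, $f$ is a morphism and this orbit is Zariski dense. Then
\[
1<\mu_p\leq\underline\alpha_f(x)\leq\overline\alpha_f(x)\leq\lambda_1(f).
\]
In particular, $\alpha_f(x)=\lambda_1(f)$ if $\mu_1=\mu_p$.
\end{thm}

The proof follows the number field arguments of Matsuzawa--Wang, Xie and Song--Xie--Yang \cite{MW,Xie1,SXY}, with Theorem~\ref{thm:main} in place of Northcott's theorem.

For a general map, one might expect that only isotrivial factors can slow down a dense orbit, so that $\underline\alpha_f(x)$ is at least the first dynamical degree of $f$ relative to some isotrivial factor. Theorem~\ref{thm:main} proves this for bounded orbits. In general it is false.

\begin{thm}\label{thm:ex}
Let $B$ be an elliptic curve. There are a surjective endomorphism $f$ of a smooth projective fourfold $X$ over $K$, with multipliers $(4,4,2,1)$, and a marked point $x$ such that:
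\begin{enumerate}
\item the orbit of $x$ is Zariski dense and $h(f^n(x))=O(n^2)$, so that $\alpha_f(x)=1$;
\item for every finite extension $K'/K$, every constant factor of $f$ over $K'$ has relative first dynamical degree at least $2$.
\end{enumerate}
\end{thm}

Thus ``bounded'' cannot be replaced by ``of polynomial growth'' in Theorem~\ref{thm:main}. One statement remains which we can neither prove nor disprove: that a dense orbit with $\underline\alpha_f(x)<\lambda_1(f)$ forces an isotrivial factor with the same \emph{first} dynamical degree as $f$. Our example has such a factor. Theorem~\ref{thm:KS} settles this statement only for cohomologically hyperbolic maps with $\mu_1=\mu_p$.

\subsection{Examples}
Under (H1), Theorem~\ref{thm:xie}(1) below shows that every multiplier is $\lambda_+$ or $\lambda_-^{-1}$. So $f$ is cohomologically hyperbolic with $\mu_1=\mu_p$, and Theorem~\ref{thm:KS} contains \cite[Theorem 1.4]{Zh}, again without (H2). The same condition on the multipliers holds for every rational map with $\lambda_1>\lambda_2$. It also holds for regular polynomial automorphisms of affine space in any dimension, whose dense orbits are generic by \cite{BGT}.

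A product of two surface automorphisms with distinct positive entropies violates (H1), but Theorem~\ref{thm:heights} applies to it.

Hyperbolicity cannot be dropped from Theorem~\ref{thm:main}(3). Indeed, take the product of a constant surface automorphism of positive entropy with the identity of a non-isotrivial elliptic curve. This map is not birationally isotrivial, and it satisfies the hypothesis of Theorem~\ref{thm:main} with $\delta=2$.

\section{Neutral extensions}\label{sec:neutral}

\subsection{Definitions and basic properties}
A \emph{system} is a finitely generated field $F$ over $\C$ with a $\C$-endomorphism $\sigma$. Equivalently, it is a dominant rational self-map of a complex variety, up to birational conjugacy. In this section that map is denoted by $f$. A \emph{factor} is a subfield $E\supset\C$ with $\sigma(E)\subset E$.

Represent $F/E$ by a surjective morphism of projective varieties $V\to W$, with generic fiber $V_w$ of dimension $e$. For a big and nef divisor $H$ on $V$, the \emph{relative dynamical degrees} are
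\[
\lambda_j(F/E)=\lim_{n\to\infty}\big((f^n)^*H^j\cdot H^{e-j}\cdot V_w\big)^{1/n},\qquad 0\leq j\leq e.
\]
By \cite{DN,Dang,Tru}, these limits exist, do not depend on the choices, are at least $1$, and form a log-concave sequence. They satisfy the product formula
\[
\lambda_l(F/\C)=\max_{i+j=l}\lambda_i(E/\C)\,\lambda_j(F/E).
\]
The same results hold over any algebraically closed ground field.

Let $\Sp(F/E)$ be the multiset of the ratios $\lambda_j(F/E)/\lambda_{j-1}(F/E)$. By log-concavity, the product formula says that
\begin{equation}\label{eq:product}
\Sp(F/\C)=\Sp(E/\C)\sqcup\Sp(F/E).
\end{equation}
We call $F/E$ \emph{neutral} if every element of $\Sp(F/E)$ equals $1$. Equivalently, $e=0$ or $\lambda_1(F/E)=1$. This property is unchanged when $\sigma$ is replaced by an iterate.

\begin{lem}\label{lem:basic}
All fields below are factors of a given system.
\begin{enumerate}
\item[(a)] If $D\subset E\subset F$, then $F/D$ is neutral if and only if $F/E$ and $E/D$ are neutral.
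\item[(b)] If $F=E(u_1,\dots,u_r)$ and $\sigma(u_i)\in E+\sum_jEu_j$ for all $i$, then $F/E$ is neutral.
\item[(c)] If $F$ and $E'$ contain $E$ and are algebraically independent over $E$, then $FE'/E'$ is neutral if and only if $F/E$ is neutral.
\end{enumerate}
\end{lem}
\begin{proof}
(a) By \eqref{eq:product}, $\Sp(F/D)=\Sp(E/D)\sqcup\Sp(F/E)$.

(b) Embed $V$ in $W\times\Pbb^r$ by $[1:u_1:\dots:u_r]$, and take $H=H_W+\mathcal O(1)$ with $H_W$ ample on $W$. Each $\sigma^n(u_i)$ lies in $E+\sum_jEu_j$. So on $V_w$ the class $(f^n)^*H$ is given by a linear subsystem of $|\mathcal O(1)|$. Hence $(f^n)^*H\cdot H^{e-1}\cdot V_w\leq\deg V_w$ for all $n$.

(c) Represent $E'/E$ by $W'\to W$. Then $FE'$ is the function field of a component $V'$ of $V\times_WW'$. The geometric generic fiber of $V'\to W'$ is a union of components of the geometric generic fiber of $V\to W$. The latter components are conjugate over $E$, so they contribute equally to the intersection numbers. Use on $V'$ the sum of $H$ and an ample class from $W'$. The sequences defining $\lambda_1(FE'/E')$ and $\lambda_1(F/E)$ then differ by a constant factor.
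\end{proof}

\subsection{The core}
\begin{thm}\label{thm:core}
Every system $(F,\sigma)$ has a factor $F^c$ with the following properties.
\begin{enumerate}
\item $F^c$ is algebraically closed in $F$, and $F/F^c$ is neutral.
\item Let $(G,\tau)$ be a system having $(F,\sigma^m)$ as a factor for some $m\geq1$, and let $L$ be a factor of $G$. If $G/F$ and $G/L$ are neutral, then every element of $F^c$ is algebraic over $L$.
\end{enumerate}
\end{thm}

Taking $G=F$ shows that $F^c$ is the smallest factor satisfying (1). We call it the \emph{core} of $F$.

\begin{proof}
Let $V$ be a projective model of $F$, and let $\Omega$ be an algebraically closed field of infinite transcendence degree over $\C$. The letters $x,y,z$ denote points of $V(\Omega)$ that are generic over $\C$. Write $\langle x\rangle$ for the algebraic closure of $\C(x)$ in $\Omega$, and note that $\langle f(x)\rangle=\langle x\rangle$.

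The \emph{locus} of a tuple is its Zariski closure over $\C$. A tuple is \emph{periodic} if it has the same locus as its image under some $f^m$, acting diagonally. The field that it generates is then a system. Write $x\approx y$ if $(x,y)$ is periodic and $\C(x,y)/\C(y)$ is neutral. This relation is symmetric by \eqref{eq:product}, and it implies $f(x)\approx f(y)$ by Lemma~\ref{lem:basic}(a). Write $x\sim y$ if $f^n(x)\approx f^n(y)$ for all large $n$.

\smallskip
\emph{Step 1. If $x\sim y$, $y\sim z$, and $x,z$ are algebraically independent over $\C(y)$, then $x\sim z$.}

We may assume that $x\approx y$ and $y\approx z$, with a common period $m$ and with loci $R$ and $R'$. By independence, the locus of $f^{mn}(x,y,z)$ is, for each $n$, a component of $R\times_VR'$. There are finitely many components, so after applying an iterate we may assume that $(x,y,z)$ is periodic. By Lemma~\ref{lem:basic}(c), $\C(x,y,z)/\C(y,z)$ is neutral. By Lemma~\ref{lem:basic}(a), so are $\C(x,y,z)/\C(z)$ and $\C(x,z)/\C(z)$.

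\smallskip
\emph{Step 2. Maximal pairs.}

Let $e$ be the largest transcendence degree of $\C(x,y)/\C(y)$ for $x\sim y$, and call a pair \emph{maximal} if it attains $e$. All generic points are conjugate under $\mathrm{Aut}(\Omega/\C)$, so every $y$ belongs to a maximal pair. Put
\[
A(y)=\bigcap_{z\sim y}\langle z\rangle .
\]
We claim that for a maximal pair $(x,y)$,
\begin{equation}\label{eq:max}
A(x)=A(y)=\langle x\rangle\cap\langle y\rangle,\quad\text{and $x$ has transcendence degree $e$ over this field.}
\end{equation}

Let $Z$ be the Zariski closure of $x$ over $\langle y\rangle$, which has dimension $e$, and let $D\subset\langle y\rangle$ be its field of definition. Given $z\sim y$, choose a point $x'$ of $Z$ that is generic over $\langle y\rangle\langle z\rangle$. Then $x'\sim y$, and $x'\sim z$ by Step 1. The Zariski closure of $x'$ over $\langle z\rangle$ is irreducible, contains $Z$, and has dimension at most $e$. So it equals $Z$, and $D\subset\langle z\rangle$. This proves that
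\[
D\subset A(y)\subset\langle x\rangle\cap\langle y\rangle\subset\langle y\rangle .
\]
The point $x$ has transcendence degree $e$ over the first and the last of these fields, hence over all four. The two middle fields are algebraically closed subfields of $\langle x\rangle$, so they coincide. The pair $(y,x)$ is maximal too, and \eqref{eq:max} follows.

\smallskip
\emph{Step 3. Proof of \textup{(1)}.}

Define $F^c=\{\varphi\in F:\varphi(y)\in A(y)\}$. This field does not depend on $y$ and is algebraically closed in $F$. Let $E_y=A(y)\cap\C(y)$ be its image in $\C(y)$. Since $A(y)$ is stable under $\mathrm{Aut}(\Omega/\C(y))$, it contains the conjugates over $\C(y)$ of each of its elements. Hence $A(y)$ is algebraic over $E_y$.

Every generic point is of the form $f(z)$, and $f(z)\sim f(y)$ if and only if $z\sim y$. So $A(f(y))=A(y)$, and therefore $\sigma(F^c)\subset F^c$.

Choose a maximal pair with $x\approx y$. The extension $\C(x,y)/E_x(y)$ is neutral by Lemma~\ref{lem:basic}(a). By \eqref{eq:max}, $E_x(y)\subset\langle y\rangle$, and $x$ has transcendence degree $e$ over both $E_x$ and $E_x(y)$. So $\C(x)$ and $E_x(y)$ are algebraically independent over $E_x$. By Lemma~\ref{lem:basic}(c), $\C(x)/E_x$ is neutral.

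\smallskip
\emph{Step 4. Proof of \textup{(2)}.}

We may replace $L$ by its algebraic closure in $G$. Then $G\otimes_LG$ is a domain. Its endomorphism $\tau\otimes\tau$ is injective, because the image has the same transcendence degree as the source. So $G'=\Frac(G\otimes_LG)$ is a system, which we embed in $\Omega$.

Let $G_1,G_2$ be the two copies of $G$ in $G'$, and let $y,z$ be the generic points given by the two copies of $F$. The pair $(y,z)$ is periodic. By Lemma~\ref{lem:basic}(c), $G'/G_2$ is neutral. By Lemma~\ref{lem:basic}(a), so are $G'/\C(z)$ and $\C(y,z)/\C(z)$. Thus $y\approx z$, and $E_y\subset G_1$ is algebraic over $G_2$. As $G_1$ and $G_2$ are algebraically independent over $L$, the field $E_y$ is algebraic over $L$.
\end{proof}

\section{Sparsity of bounded orbits}

\subsection{Differential equations for bounded height}
We refer to \cite{Kol} for differential algebra. Choose a finite morphism $B\to\Pbb^b$ under which a hyperplane pulls back to a multiple of our ample divisor. Let $t=(t_1,\dots,t_b)$ be affine coordinates. The height on $\Kbar$ is then proportional to the standard height $h_0$ of $\overline{\C(t)}$.

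Take $c_1,\dots,c_b\in\C$ linearly independent over $\Q$, and put $\partial=\sum c_it_i\,\partial/\partial t_i$. Distinct monomials are eigenvectors of $\partial$ with distinct eigenvalues, so the field of constants of $\C(t)$ is $\C$. The derivation extends uniquely to $K$ and $\Kbar$, with the same constants.

Let $G\supset K$ be a differential field with field of constants $L$. Then $L$ is algebraically closed in $G$, and $K$ and $L$ are linearly disjoint over $\C$. For $a,a'\in G$, let $w_r(a,a')$ be the Wronskian of the elements
\[
t^\nu a^i(a')^{r-i},\qquad|\nu|\leq r,\quad0\leq i\leq r.
\]
It vanishes if and only if these elements are linearly dependent over $L$. Define
\[
\Lambda_r=\{[x_0:\dots:x_s]\in X(\Kbar): w_r(x_i,x_j)=0\text{ for all }i,j\}.
\]
This set does not depend on the scaling of the coordinates.

\begin{lem}\label{lem:wr}
Every set of points of bounded height and degree lies in some $\Lambda_r$. Conversely, the height is bounded on each $\Lambda_r$.
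\end{lem}
\begin{proof}
Let $a\in\Kbar$, and let $P\in\C[t,T]$ be irreducible with $P(t,a)=0$. Then $\deg_TP=[\C(t,a):\C(t)]$, and Gauss's lemma gives $\deg_tP=h_0(a)\deg_TP$. Apply this to the ratios $x_i/x_j$.
\end{proof}

For a $K$-algebra $A$, let $J(A)$ be the differential $K$-algebra freely generated by $A$. Every $K$-homomorphism from $A$ to a differential $K$-algebra extends uniquely to a differential homomorphism on $J(A)$. In particular, elements of $J(A)$ can be evaluated at the $\Kbar$-points of $\operatorname{Spec}A$. The functor $J$ commutes with localization.

Suppose that $A$ is a localization of a finitely generated $K$-algebra. By the Ritt--Raudenbush theorem, the radical differential ideals of $J(A)$ satisfy the ascending chain condition. Each of them has finitely many minimal primes, and these are differential ideals.

\subsection{The constant factor}
Let $F=K(X)$ and $\sigma=f^*$. We view $F$ as a system over $\C$, namely the total space of the family. Write $S_N=S_N(C,\delta)$, and assume that each $S_N$ is Zariski dense.

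\begin{prop}\label{prop:factor}
The fields $F^c$ and $K$ are linearly disjoint over $\C$. Let $(Y,g)$ be a projective model of $F^c$, and let $\pi\colon X\dashrightarrow Y_K$ be given by the inclusion $KF^c\subset F$. Then assertions \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main} hold.
\end{prop}
\begin{proof}
The map $\sigma$ extends to an endomorphism of $R=J(F)$ commuting with $\partial$. Each $\rho\in R$ can be evaluated at the $\Kbar$-points of a dense open subset of $X$. On a smaller such subset, $(\partial\rho)(x)=\partial(\rho(x))$ and $(\sigma\rho)(x)=\rho(f(x))$.

Let $\mathfrak a$ be the set of $\rho\in R$ that vanish on $S_N\cap U$ for some $N$ and some dense open $U$. It is a radical differential ideal. It is proper because the $S_N$ are dense, and $\sigma(\mathfrak a)\subset\mathfrak a$ because $f(S_{N+1})\subset S_N$. Let $\varphi_1,\dots,\varphi_s$ be affine coordinates generating $F$ over $K$. By Lemma~\ref{lem:wr}, there is $r$ such that $w_r(\varphi_i,1)\in\mathfrak a$ for all $i$.

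The increasing union $\mathfrak b=\bigcup_n\sigma^{-n}(\mathfrak a)$ is a proper radical differential ideal with $\sigma^{-1}(\mathfrak b)=\mathfrak b$. Let $\mathfrak p_1,\dots,\mathfrak p_l$ be its minimal primes. Since $\mathfrak b=\bigcap_j\sigma^{-1}(\mathfrak p_j)$, each $\mathfrak p_i$ is one of the $\sigma^{-1}(\mathfrak p_j)$. So $\sigma^{-1}$ permutes these primes. Fix one of them, say $\mathfrak p$, and $m\geq1$ with $\sigma^{-m}(\mathfrak p)=\mathfrak p$. Then
\[
G=\Frac(R/\mathfrak p)
\]
is a differential field, generated as such by its subfield $F$. The map $\sigma^m$ induces an endomorphism $\tau$ of $G$ commuting with $\partial$. Let $L$ be the field of constants of $G$. It is stable under $\tau$.

\smallskip
\emph{The field $G$ is finitely generated, and $G/L$ is neutral.}
We have $w_r(\varphi_i,1)=0$ in $G$, and $t_1,\dots,t_b$ are algebraically independent over $L$. So the $\varphi_i$ are algebraic over $KL'$ for some finitely generated subfield $L'\subset L$. The field $KL'$ is stable under $\partial$, hence so is its finite extension $FL'$. Therefore $G=FL'$. It follows that $G$ is finitely generated over $\C$ and finite over $KL$. As $\tau$ fixes $K$ pointwise, $KL/L$ is neutral by Lemma~\ref{lem:basic}(b), and so is $G/L$.

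\smallskip
\emph{The extension $G/F$ is neutral.}
Let $F_j$ be generated over $K$ by the $\partial^n\varphi_i$ with $n\leq j$. Thus $F_0=F$, and $F_j=G$ for large $j$. The chain rule gives
\[
\partial F_j\subset F_j+\sum_iF_j\,\partial^{j+1}\varphi_i .
\]
If $\tau(F_j)\subset F_j$, then $\tau(\partial^{j+1}\varphi_i)=\partial(\tau(\partial^j\varphi_i))$ lies in the right-hand side. By induction, each $F_j$ is a factor of $G$, and $F_{j+1}/F_j$ is neutral by Lemma~\ref{lem:basic}(b). Hence $G/F$ is neutral.

\smallskip
By Theorem~\ref{thm:core}(2), $F^c$ is algebraic over $L$. Therefore $F^c\subset L$, and $F^c$ is linearly disjoint from $K$. The extension $F/KF^c$ is neutral because $F/F^c$ is. Together with the product formula over $\Kbar$, this proves (1).

We have also shown that $\partial(F^c)\subset\mathfrak p$ for every minimal prime $\mathfrak p$ of $\mathfrak b$. So $\partial(F^c)\subset\mathfrak b$. Let $\psi_1,\dots,\psi_q$ generate $F^c$. For some $n$, all the elements $\partial(\sigma^n\psi_j)$ lie in $\mathfrak a$. Hence the functions $\sigma^n\psi_j$ take values in $\C$ on some set $S_N\cap U$. As $F^c$ is algebraic over $\sigma^n(F^c)$, the $\psi_j$ do so too after shrinking $U$. This proves (2).
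\end{proof}

\begin{prop}\label{prop:hyp}
Assertion \textup{(3)} of Theorem~\ref{thm:main} holds.
\end{prop}
\begin{proof}
Put $E=F^c$. Since no multiplier of $f$ equals $1$, assertion (1) shows that $F$ is finite over $KE=E(B)$ and that $g$ is cohomologically hyperbolic. By \eqref{eq:product}, every element of $E$ fixed by $\sigma$ then lies in $\C$.

Let $\Delta\subset B_E$ be the reduced branch divisor of $F/E(B)$. As $E$ is algebraically closed in $F$, the ring $F\otimes_{E,\sigma}E$ is a field. It is an extension of $E(B)$ of the same degree as $F$. So the $E(B)$-homomorphism $F\otimes_{E,\sigma}E\to F$, $a\otimes u\mapsto\sigma(a)u$, is an isomorphism. Hence $\Delta$ equals its conjugate under $\sigma$. The ratios of its Chow coordinates are therefore fixed by $\sigma$, and $\Delta$ comes from a divisor $\Delta_0\subset B$.

By purity of the branch locus, $F\otimes_E\overline E$ is the function field of a finite \'etale cover of $(B\setminus\Delta_0)_{\overline E}$. In characteristic zero, such a cover is defined over $\C$ \cite[Exp.~XIII, 4.6]{SGA}. So $F\overline E=K'\overline E$ for a finite extension $K'/K$.

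The field $FK'=K'(X)$ lies between $K'E$ and $K'\overline E$. By Galois theory it equals $K'E_1$, where $E_1$ is the algebraic closure of $E$ in $K'(X)$. The field $E_1$ is stable under $f^*$ and linearly disjoint from $K'$ over $\C$. Thus $f$ is birationally conjugate over $K'$ to a constant system.

Finally, since $E$ is algebraically closed in $F$, the total space has irreducible general fibers over $Y$. So, on a suitable dense open subset of $X$, the fiber of $\pi$ over a general $y\in Y(\C)$ is a single closed point of degree $\deg\pi$. By (2), one such fiber contains a point of degree at most $\delta$. Hence $\deg\pi\leq\delta$, and $\pi$ is birational if $\delta=1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aut}]
Suppose that $h(f^n(x))$ does not tend to infinity. By Lemma~\ref{lem:wr}, there is $r$ such that $I=\{n\geq0:f^n(x)\in\Lambda_r\}$ is infinite.

Truncating $J$ at order $l$ gives the $l$-th prolongation $X^{(l)}$ of $X$ \cite{Bui}. It is a smooth quasi-projective $K$-variety, on which $f$ induces an automorphism. Taking jets gives an equivariant map $X(\Kbar)\to X^{(l)}(\Kbar)$. For large $l$, the set $\Lambda_r$ is the preimage of a Zariski closed subset.

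For an \'etale endomorphism of a quasi-projective variety in characteristic zero, the return times of an orbit to a closed subset form a finite union of arithmetic progressions and points \cite{BGT}. So $I$ contains an infinite progression, along which the height is bounded. Since $h\circ f\leq c(h+1)$ for some $c$, the whole forward orbit has bounded height. If this orbit is dense, Theorem~\ref{thm:main} applies.
\end{proof}

\section{Geometric canonical height functions}\label{sec:heights}

We use two theorems of Xie, valid over any field: \cite[Theorems 1.3 and 1.4]{Xie2} for (1), and \cite[Theorem 3.7]{Xie1} for (2).

\begin{thm}[Xie]\label{thm:xie}
Let $f$ be a dominant rational self-map of a projective variety $X$, and let $H$ be ample.
\begin{enumerate}
\item Suppose that $f$ is a morphism, and let $S\subset\R$. The sum of the generalized eigenspaces of $f^*$ on $N^1(X)_\R$ with eigenvalues in $S$ contains a big class if and only if $S$ contains every multiplier of $f$.
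\item Let $1\leq i\leq d$ and $0<\epsilon<1$. For all large $m$, the class
\[
(f^{2m})^*H+(\mu_i\mu_{i+1})^mH-(\epsilon\mu_i)^m(f^m)^*H
\]
is big on a model that resolves $f^m$ and $f^{2m}$.
\end{enumerate}
\end{thm}

Let $X$ be normal and let $f$ be a cohomologically hyperbolic surjective endomorphism. Since $\Pic^0(X_{\Kbar})$ is an abelian variety, a nonzero polynomial annihilates $f^*$ on $\Pic(X_{\Kbar})_\R$. So the generalized eigenspaces in $\Pic(X_{\Kbar})_\R$ map onto those in $N^1(X_{\Kbar})_\R$.

By Theorem~\ref{thm:xie}(1), there is therefore a big class $D=D^++D^-$, where $D^\pm$ lies in a finite-dimensional $f^*$-stable subspace $P^\pm\subset\Pic(X_{\Kbar})_\R$. The eigenvalues of $f^*$ are among $\mu_1,\dots,\mu_p$ on $P^+$, and among $\mu_{p+1},\dots,\mu_d$ on $P^-$.

Let $T_\pm$ be the transpose of $f^*|_{P^\pm}$. Weil heights for a basis of $P^\pm$ give a function $\hv^\pm\colon X(\Kbar)\to(P^\pm)^\vee$ with
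\begin{equation}\label{eq:funct}
\hv^\pm\circ f=T_\pm\hv^\pm+O(1),\qquad\|\hv^\pm\|=O(h+1),
\end{equation}
for any fixed norms. Outside the augmented base locus $\Bp(D)$, the height $h$ is bounded by an affine function of the height attached to $D$. Hence
\begin{equation}\label{eq:big}
h=O(\|\hv^+\|+\|\hv^-\|+1)\quad\text{outside }\Bp(D).
\end{equation}

The operators $T_+^{-1}$ and $T_-$ have spectral radius less than $1$. As in \cite{KS2}, telescoping shows that the limits
\[
\hat\hv^+=\lim_{n\to\infty}T_+^{-n}\,\hv^+\circ f^n,\qquad\hat\hv^-=\lim_{n\to\infty}T_-^{n}\,\hv^-\circ f^{-n}
\]
exist, the second one when $f$ is an automorphism. They satisfy $\hat\hv^\pm=\hv^\pm+O(1)$ and $\hat\hv^\pm\circ f=T_\pm\hat\hv^\pm$. We set $\hhat^\pm=\|\hat\hv^\pm\|$. Under (H1), one may take $P^\pm=\R D^\pm$.

Now let $f$ be an automorphism, and put $\Bp=\bigcap_{n\in\Z}f^n(\Bp(D))$. This is a proper invariant closed subset, and finitely many terms suffice in the intersection. Applying \eqref{eq:big} to the corresponding iterates, we find $c>0$ with
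\begin{equation}\label{eq:compare}
h\leq c(\hhat+1)\quad\text{outside }\Bp.
\end{equation}
So a point $x\notin\Bp$ is stable if and only if its two-sided orbit has bounded height, and the bound is then $c$.

\begin{proof}[Proof of Theorem~\ref{thm:heights}]
(1) Choose $r$ such that $\Lambda_r$ contains all points of degree at most $\delta$ and height at most $2c$. Consider the Kolchin topology on $X(\Kbar)$, whose closed sets are cut out on each affine chart $\operatorname{Spec}A$ by elements of $J(A)$. It is Noetherian by the Ritt--Raudenbush theorem. The set $\Lambda_r$ is closed and $f$ is a homeomorphism. Hence there is $N$ with
\[
\bigcap_{|n|\leq N}f^{-n}(\Lambda_r)=\bigcap_{n\in\Z}f^{-n}(\Lambda_r).
\]
Choose $\varepsilon>0$ so that $\hhat(x)<\varepsilon$ implies $\hhat(f^n(x))\leq1$ for $|n|\leq N$. If $x\notin\Bp$ has degree at most $\delta$ and $\hhat(x)<\varepsilon$, then \eqref{eq:compare} puts $x$ in the intersection above. By Lemma~\ref{lem:wr} its orbit has bounded height, so $\hhat(x)=0$.

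If $\hhat^+(x)=0$, then $\hhat(f^n(x))=\|T_-^n\hat\hv^-(x)\|$ tends to $0$. So $f^n(x)$ is stable for large $n$, and so is $x$. The case $\hhat^-(x)=0$ is symmetric.

(2) The set in question is invariant, so the components of its closure are periodic. Let $W$ be a component of positive dimension and period $m$. As $W\not\subset\Bp$, some class $(f^n)^*D$ has big restriction to $W$. This restriction lies in a sum of generalized eigenspaces of $(f^m|_W)^*$ with eigenvalues among the $\mu_i^m$. By Theorem~\ref{thm:xie}(1), $f^m|_W$ is cohomologically hyperbolic.

A dense subset of $W$ consists of points of degree at most $\delta$ whose orbits have height at most $c$. Theorem~\ref{thm:main}(3), applied over a finite extension of $K$ on which $W$ is defined, shows that $f^m|_W$ is birationally isotrivial.
\end{proof}

\section{Arithmetic degrees}

\subsection{Cohomologically hyperbolic maps}
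\begin{proof}[Proof of Theorem~\ref{thm:KS}]
Put $h_n=h(f^n(x))$. The degrees of the points $f^n(x)$ are bounded by that of $x$.

\smallskip
\emph{Upper bound.} There are numbers $a_m\geq1$ with $a_m^{1/m}\to\lambda_1(f)$ such that $a_mH-(f^m)^*H$ is big, by Siu's inequality \cite[Theorem 2.2.15]{Laz}. If $f$ is a morphism, this class can be taken ample, since $\lambda_1(f)$ is the spectral radius of $f^*$ on $N^1(X_{\Kbar})_\R$. Under either assumption on the orbit, $h_{n+m}\leq a_mh_n+O(1)$ for large $n$. Hence $\overline\alpha_f(x)\leq\lambda_1(f)$.

\smallskip
\emph{Lower bound for morphisms.} If $\hat\hv^+(x)\neq0$, then
\[
\|\hat\hv^+(f^n(x))\|\geq\|\hat\hv^+(x)\|/\|T_+^{-n}\|,
\]
and \eqref{eq:funct} gives $\underline\alpha_f(x)\geq\mu_p$.

Suppose that $\hat\hv^+(x)=0$. Then $\hv^+$ is bounded on the forward orbit. So is $\hv^-$, by \eqref{eq:funct}, because $T_-$ has spectral radius less than $1$. By \eqref{eq:big}, there is $C$ with $h_n\leq C$ whenever $f^n(x)\notin\Bp(D)$. For each $N$, the points of the orbit outside $\bigcup_{j\leq N}f^{-j}(\Bp(D))$ are Zariski dense, and they lie in $S_N(C,\delta)$, where $\delta$ is the degree of $x$. This contradicts Theorem~\ref{thm:main}(3).

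\smallskip
\emph{Lower bound for generic orbits.} Take $\epsilon<1$ close enough to $1$ that $\epsilon^2\mu_p>1>\epsilon^{-2}\mu_{p+1}$. Put $\beta=(\epsilon^2\mu_p)^m$ and $\gamma=(\epsilon^{-2}\mu_{p+1})^m$. For large $m$ we have $\beta+\gamma\leq(\epsilon\mu_p)^m$, and Theorem~\ref{thm:xie}(2) applies. The height attached to a big class is bounded below on a dense open set. So there are $c'\geq0$ and $n_0$ with
\[
h_{n+2m}+\beta\gamma h_n\geq(\beta+\gamma)h_{n+m}-c'\qquad(n\geq n_0).
\]
The numbers $u_n=h_{n+m}-\gamma h_n-c'/(\beta-1)$ therefore satisfy $u_{n+m}\geq\beta u_n$ for $n\geq n_0$.

If $u_n\leq0$ for all $n\geq n_0$, then $(h_n)$ is bounded since $\gamma<1$. This contradicts Theorem~\ref{thm:main}(3). So $u_{n_1}>0$ for some $n_1\geq n_0$, and $h_{n_1+(j+1)m}\geq\beta^ju_{n_1}$ for all $j\geq0$. Since $h_{n+1}=O(h_n+1)$, it follows that $\underline\alpha_f(x)\geq\beta^{1/m}=\epsilon^2\mu_p$. Now let $\epsilon\to1$.
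\end{proof}

\subsection{Proof of Theorem~\ref{thm:ex}}
Let $B=E$ be an elliptic curve, identified with its dual. For morphisms $a,a'$ from a variety to $E$, let $\langle a,a'\rangle$ be the pullback by $(a,a')$ of the normalized Poincar\'e bundle. Its class is additive in $a$ and in $a'$. On $A=E^4$, with coordinates $(t,z,u,v)$, define
\[
g(t,z,u,v)=(t,\ z+t,\ 2u,\ 2v-2u),\qquad\Lcal=\langle z,u\rangle+\langle t,v\rangle .
\]
Then $g$ is finite and \'etale, and $g^*\Lcal\simeq2\Lcal$. The bundle $\Lcal$ is not torsion, since it restricts to the Poincar\'e bundle on $\{t=v=0\}$.

Let $\rho\colon\Xcal\to A$ be the $\Pbb^1$-bundle compactifying the total space of $\Lcal$, with zero and infinity sections $\Sigma_0$ and $\Sigma_\infty$. Squaring in the fibers defines an endomorphism $f$ of $\Xcal$ above $g$, with $f^*\Sigma_0=2\Sigma_0$ and $f^*\Sigma_\infty=2\Sigma_\infty$. Let $X$ be the generic fiber of $t\colon\Xcal\to B$. By the product formula, its multipliers are $4,4$ from $(u,v)$, then $2$ from the fibers of $\rho$, and $1$ from $z$.

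Fix a non-torsion point $u_0\in E(\C)$. The bundle $\Lcal$ is trivial along the curve $t\mapsto(t,0,u_0,0)$. A trivialization lifts this curve to a section $x\colon B\to\Xcal$ disjoint from $\Sigma_0\cup\Sigma_\infty$. Each $f^n\circ x$ is also disjoint from $\Sigma_0\cup\Sigma_\infty$, and it lies above
\[
t\longmapsto(t,\ nt,\ 2^nu_0,\ -n2^nu_0).
\]
The variety $\Xcal$ has an ample class of the form $\Sigma_\infty+\rho^*H_A$. Its degree on $f^n\circ x$ is $O(n^2)$. So $h(f^n(x))=O(n^2)$.

\subsubsection*{The orbit is dense}
For all but countably many $t_0\in E(\C)$, the points $t_0$ and $u_0$ are independent over $\End(E)$. For such $t_0$, we claim that the points $(nt_0,2^nu_0,-n2^nu_0)$ are dense in $E^3$.

By Faltings's theorem \cite{Fal}, the closure of a subset of a finitely generated subgroup is a finite union of translates of abelian subvarieties. If the claim failed, there would be a nonzero $(a_1,a_2,a_3)\in\End(E)^3$ for which $na_1t_0+2^n(a_2-na_3)u_0$ takes the same value for infinitely many $n$. Independence forces $a_1=0$, and then $a_2=a_3=0$, a contradiction.

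So the closure $Z\subset\Xcal$ of the union of the curves $f^n(x(B))$ dominates $A$. Suppose that $Z\neq\Xcal$. The components of $Z$ that dominate $A$ are divisors different from $\Sigma_0$ and $\Sigma_\infty$, and $f$ maps each of them onto one of them. So one of them, say $\Sigma$, satisfies $f^m(\Sigma)=\Sigma$ for some $m\geq1$.

Let $y$ be the tautological rational section of $\rho^*\Lcal$ on $\Sigma$. Consider the valuations $w$ of $\C(\Sigma)$ that extend $\ord_\Delta$ for some prime divisor $\Delta\subset A$. Let $w(y)\in\Q$ be the order of $y$ with respect to a generator of $\Lcal$ at the generic point of $\Delta$. It is nonzero for only finitely many $w$. As $g$ is finite and \'etale, $w'=w\circ(f^m)^*$ is again such a valuation, and $w'(y)=2^mw(y)$. Hence $w(y)=0$ for all $w$.

The norm of $y$ is therefore a rational section of a positive multiple of $\Lcal$ with neither zeros nor poles. This is impossible, since $\Lcal$ is not torsion. Thus (1) holds.

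\subsubsection*{Constant factors}
Let $\pi\colon X_{K'}\dashrightarrow Y_{K'}$ be a constant factor, and put $F'=K'(X)$. The relative multipliers of $\pi$ are among $4,4,2,1$. So it suffices to show that $F'/K'(Y)$ is not neutral.

Suppose that it is. Then $F'/\C(Y)$ is neutral by Lemma~\ref{lem:basic}, and it has transcendence degree $e\geq1$. Choose a smooth projective model $V$ of $F'$ with morphisms $\nu\colon V\to\Xcal$ and $q\colon V\to Y$, and a very ample divisor $H$ on $V$.

Take a very general point $\xi\in V(\C)$. We may assume that $q$ is flat over $q(\xi)$, that $\nu$ is \'etale at $\xi$, that $\nu(\xi)\notin\Sigma_0\cup\Sigma_\infty$, and that the point $(u_1,v_1)=(u,v)(\nu(\xi))$ lies in no proper algebraic subgroup of $E^2$. Cut the fiber $V_{q(\xi)}$ by $e-1$ general members of $|H|$ through $\xi$. Let $\Gamma$ be the normalization of a component through $\xi$ of the resulting curve.

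For an ample class $N$ on $\Xcal$ we have
\[
0\leq\deg_\Gamma\nu^*(f^n)^*N\leq\nu^*(f^n)^*N\cdot H^{e-1}\cdot V_{q(\xi)},
\]
and the right-hand side grows subexponentially by neutrality. Every class is a difference of ample classes. So every eigenclass of $f^*$ with eigenvalue greater than $1$ has degree zero on $\Gamma$.

Apply this to $\Sigma_0$, to $\Sigma_\infty$, and to the pullback of a point by $u$. It follows that $\nu(\Gamma)$ avoids $\Sigma_0\cup\Sigma_\infty$ and that $u$ is constant on $\Gamma$. Then $v\circ f^n$ equals $2^nv$ plus a constant on $\Gamma$, so $v$ is constant there too.

Since $\nu(\Gamma)$ avoids both sections, $\Lcal$ is trivial on $\Gamma$. For the same reason, $\nu(\Gamma)$ is not a fiber of $\rho$, so the map $(z,t)\colon\Gamma\to E^2$ is not constant. The induced homomorphism $E^2=\Pic^0(E^2)\to\Pic^0(\Gamma)$ is therefore nonzero. It sends $(u_1,v_1)$ to
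\[
\langle z,u_1\rangle+\langle t,v_1\rangle=\Lcal|_\Gamma=0.
\]
So $(u_1,v_1)$ lies in a proper algebraic subgroup of $E^2$, contrary to the choice of $\xi$. This proves (2).\qed

\end{document}
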